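\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Exp}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\hV}{\widehat V}
\newcommand{\Sine}{\text{Sine}_\beta}

\begin{document}

\title{The limit law of the maximum deviation\\ of the $\Sine$ counting process}
\author{Claude}
\date{Autonomous unpublished manuscript}
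\maketitle

\begin{abstract}
We compare the number of points of the $\Sine$ process in $[-\lambda,\lambda]$ with its mean, for $0\le\lambda\le x$. For every $\beta>0$, we show that the largest excess and the largest deficit, each centered at $\frac{2}{\pi\sqrt\beta}(\log x-\frac34\log\log x)$, converge jointly in law to randomly shifted Gumbel variables. We also find the right tails of the limits. This proves a conjecture of Holcomb and Paquette, who obtained the leading order. The proof tilts the stochastic sine equation at finitely many points and applies the method of moments.
\end{abstract}

The $\Sine$ process is the bulk limit of the Gaussian and the circular $\beta$--ensembles (\cite{VV,KS}; the two limits agree by \cite{Nakano,VV2}). We use the description of Killip and Stoiciu \cite{KS}, in logarithmic time. Let $\sigma=2/\sqrt\beta$, let $Z$ be a two--sided complex Brownian motion with independent standard real and imaginary parts, and solve
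\begin{equation}\label{eq:sde}
 d\Psi_\theta(t)=\theta e^t\,dt+\sigma\re\bigl[(e^{-i\Psi_\theta(t)}-1)\,dZ_t\bigr],
 \qquad \Psi_\theta(-\infty)=0,\quad\theta\in\R .
\end{equation}
If $U$ is uniform on $[0,2\pi)$ and independent of $Z$, then $\{\lambda:\Psi_\lambda(0)\in U+2\pi\Z\}$ is the $\Sine$ process. It is translation invariant and has intensity $1/(2\pi)$.

Let $N(\lambda)$ be the number of its points in $[-\lambda,\lambda]$, and put
\[
 M(\lambda)=2\pi N(\lambda)-2\lambda,\qquad
 \mathfrak m(x)=\tfrac{4}{\sqrt\beta}\bigl(\log x-\tfrac34\log\log x\bigr).
\]
Holcomb and Paquette \cite[Theorem 1]{HP} proved that $\sup_{0\le\lambda\le x}M(\lambda)/\log x\to4/\sqrt\beta$ in probability. They conjectured that $\sup_{0\le\lambda\le x}M(\lambda)-\mathfrak m(x)$ converges in law \cite[Conjecture 4]{HP}. We prove this, jointly with the same statement for $-M$.

\begin{theorem}\label{thm:main}
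For every $\beta>0$ there are a constant $C_\beta\in(0,\infty)$ and random variables $D^+,D^-$, almost surely positive and finite, such that
\[
 \Bigl(\sup_{\lambda\in[0,x]}M(\lambda)-\mathfrak m(x),\ \sup_{\lambda\in[0,x]}(-M(\lambda))-\mathfrak m(x)\Bigr)
 \xrightarrow[x\to\infty]{(d)}(\xi^+,\xi^-).
\]
Here $\xi^\pm=\frac2{\sqrt\beta}\bigl(G^\pm+\log(C_\beta D^\pm)\bigr)$, where $G^+,G^-$ are standard Gumbel variables, independent of each other and of $(D^+,D^-)$. Moreover, for some constants $c_\beta^\pm\in(0,\infty)$,
\[
 \Pr(\xi^\pm>y)\sim c_\beta^\pm\,y\,e^{-\sqrt\beta\,y/2}\qquad\text{as }y\to\infty .
\]
\end{theorem}

\noindent In particular, $\sup_{[0,x]}|M|-\mathfrak m(x)$ has a limit of the same form, with $D^++D^-$ as the random factor. The variables $D^\pm$ are limits of derivative martingales built from \eqref{eq:sde}; see \eqref{eq:Dpm}.

Apart from \cite{HP}, the closest results concern the logarithm of the characteristic polynomial of the circular $\beta$--ensemble. After \cite{ABB,PZ1} treated $\beta=2$, Chhaibi, Madaule and Najnudel \cite{CMN} proved tightness of the centered maximum of its real and imaginary parts. Paquette and Zeitouni \cite{PZ2} proved convergence in law, and Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} recently identified the limit. Those theorems maximize over the whole circle. Here the size of the matrix has been sent to infinity first, and the field couples the two distant locations $\pm\lambda$. For the leading order in Hermitian ensembles see \cite{CFLW,BLZ}, and for general log--correlated Gaussian fields see \cite{DRZ}. For $M$, as far as we know, neither tightness nor the $\log\log x$ term had been established. Our proof does not invoke any of these results.

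Several of the ideas are borrowed. Oscillatory integrals and the Girsanov tilt are the tools of \cite{HP}. Barriers, entropic repulsion, conditioning on an initial segment and the indirect construction of $C_\beta$ follow the scheme of \cite{Aidekon,BDZ}. That scheme was adapted to Pr\"ufer phases in \cite{CMN,PZ2}, and \cite{PZ2} also describes the neighborhood of a near maximum by a family of diffusions.

\subsection*{Heuristic}

Write $n=\log x$ and $m_n=2n-\frac32\log n$, so that $\mathfrak m(x)=\sigma m_n$. By uniqueness in \eqref{eq:sde},
\begin{equation}\label{eq:shift}
 \text{the solution driven by $Z_{s+\cdot}$ is }(\theta,t)\mapsto\Psi_{e^{-s}\theta}(s+t).
\end{equation}
We may therefore look at $\theta\in[-1,1]$ at time $n$, rather than at $\lambda\in[-x,x]$ at time $0$. Set
\[
 N_n(\theta)=\Bigl\lfloor\frac{\Psi_\theta(n)-U}{2\pi}\Bigr\rfloor-\Bigl\lfloor\frac{\Psi_{-\theta}(n)-U}{2\pi}\Bigr\rfloor,
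 \qquad H_n(\theta)=\frac{2\pi N_n(\theta)-2\theta e^n}{\sigma},
\]
and $H_n^*(I)=\sup_{\theta\in I}H_n(\theta)-m_n$. As $H_n$ is odd, the pair in Theorem~\ref{thm:main} has the law of $(\sigma H_n^*([0,1]),\sigma H_n^*([-1,0]))$. Define also
\[
 u_\theta=\Psi_\theta-\Psi_{-\theta},\qquad
 X_\theta(t)=\frac{u_\theta(t)-2\theta e^t}{\sigma},\qquad
 V_\theta(t)=2t-X_\theta(t),\qquad w_\theta(t)=e^{t-V_\theta(t)} .
\]
Then $|H_n(\theta)-X_\theta(n)|\le2\pi/\sigma$.

The martingale $X_\theta$ resembles a Brownian motion of variance $2$ per unit time. For $\theta,\theta'>0$, the processes $X_\theta$ and $X_{\theta'}$ move together until time $\log(1/|\theta-\theta'|)$ and almost independently afterwards. By analogy with branching Brownian motion, the early evolution should affect the maximum only through the first of the two quantities
\[
 D_t(I)=\int_IV_\theta(t)w_\theta(t)\,d\theta,\qquad W_t(I)=\int_Iw_\theta(t)\,d\theta .
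\]
The next three statements make this precise. Call an interval \emph{admissible} if it is compact, has positive length and does not contain $0$.

\begin{proposition}\label{prop:D}
Let $I$ be admissible. Almost surely, as $t\to\infty$ through the integers, $W_t(I)\to0$ and $D_t(I)$ converges to a limit $D(I)\in[0,\infty)$. There is $c_I\in(0,\infty)$ such that
\begin{equation}\label{eq:laplace}
 1-\Exp e^{-\epsilon D(I)}\sim c_I\,\epsilon\log(1/\epsilon)\qquad\text{as }\epsilon\downarrow0 .
\end{equation}
The following increasing limits are almost surely nonzero:
\begin{equation}\label{eq:Dpm}
 D^\pm=\lim_{j\to\infty}D(\pm[e^{-j},1]).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:tail}
There is $C$ such that $\Pr(H_n^*([-1,1])\ge y)\le Cye^{-y}$ for all $n\ge2$ and $y\ge1$.
\end{proposition}

\begin{theorem}\label{thm:local}
There is $C_\beta\in(0,\infty)$ such that, for every finite family of disjoint admissible intervals $I_\alpha$ and all $y_\alpha\in\R$,
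\[
 \lim_{n\to\infty}\Pr\bigl(H_n^*(I_\alpha)<y_\alpha\text{ for all }\alpha\bigr)
 =\Exp\exp\Bigl(-C_\beta\sum_\alpha e^{-y_\alpha}D(I_\alpha)\Bigr).
\]
\end{theorem}

Proposition~\ref{prop:D} is proved in Section~\ref{sec:tools} and the other two in Section~\ref{sec:main}. For Theorem~\ref{thm:local}, we choose one point from each cluster of high points and show that the conditional factorial moments of their number are asymptotically those of a Poisson variable. Two choices keep this short. First, we condition at a time $r\approx\sqrt n$ that grows with $n$. After tilting, the paths of separated points can then be coupled with independent Brownian motions, with a failure probability far below any ballot probability. Second, $N_n$ is monotone and integer valued, so the crossing of a given level is decided exactly on a lattice adapted to that level. A cluster then involves only finitely many diffusions.

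\begin{remark}
We do not compute $C_\beta$. In view of \cite{LNPZ}, one expects $D^\pm$ to be masses of a critical Gaussian multiplicative chaos. We do not address that identification.
\end{remark}

\section{Background tools}\label{sec:tools}

We use the following known facts. Equation \eqref{eq:sde} has a unique strong solution. It is continuous in $(\theta,t)$, increasing in $\theta$, and satisfies $\Exp\Psi_\theta(t)=\theta e^t$ (see \cite[Proposition 4.5]{KS}, \cite[Section 8]{VV2} and \cite[Section 2]{QV}). Hence $u_\theta$ and $N_n(\theta)$ are nondecreasing in $\theta$, and
\begin{equation}\label{eq:mono}
 V_{\theta'}(t)\le V_\theta(t)+\tfrac2\sigma(\theta'-\theta)e^t\qquad\text{for }\theta\le\theta'.
\end{equation}
By \cite{HV}, for a fixed bounded interval $J$ and $j\to\infty$,
\begin{equation}\label{eq:over}
 \Pr(\Sine\text{ has at least $j$ points in }J)=\exp\bigl(-\tfrac\beta2j^2\log j+O(j^2)\bigr).
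\end{equation}
In particular $|X_\theta(0)|$ has all exponential moments, locally uniformly in $\theta$.

Let $\F_t$ be generated by the increments of $Z$ up to time $t$. Constants $c,C>0$, and those implicit in $O(\cdot)$, are deterministic. They may depend on $\beta$, on the admissible intervals in use, and on the number $k$ of points considered. We take $n$ large and fix the notation
\begin{equation}\label{eq:param}
 r=\lfloor\sqrt n\rfloor,\quad \rho=e^{-r+(\log n)^2},\quad a=\tfrac32\log n,\quad R=n^{1/100},\quad f(s)=\min(s^{1/10},R).
\end{equation}
Brownian motions denoted by $B$ or $B'$ have variance $2$ per unit time.

\subsection*{Oscillatory integrals}

Put $Y_\theta(t)=\re\int_0^te^{-i\Psi_\theta}dZ$. Then
\begin{equation}\label{eq:bracket}
 dX_\theta=dY_\theta-dY_{-\theta},\qquad d[Y_\theta,Y_{\theta'}]=\cos(\Psi_\theta-\Psi_{\theta'})\,dt .
\end{equation}
The cross brackets are controlled by the following variant of an estimate in \cite{HP}.

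\begin{lemma}\label{lem:osc}
Let $Q$ be a probability measure under which $dZ=d\tilde Z+b\,dt$ on $[s,T]$, where $\tilde Z$ is a complex Brownian motion and $b$ is adapted with $|b|\le b_0$. There is $C=C(\beta,b_0)$ such that, for $\theta\ne\theta'$ and $q\ge0$,
\[
 Q\Bigl(\sup_{s\le t\le T}\Bigl|\int_s^te^{i(\Psi_\theta-\Psi_{\theta'})}\,dt'\Bigr|\ge\frac{q}{e^s|\theta-\theta'|}\Bigm|\F_s\Bigr)\le Ce^{-q^2/C}.
\]
\end{lemma}

\begin{proof}
With $\psi=\Psi_\theta-\Psi_{\theta'}$, It\^o's formula gives
\[
 d(e^{-t+i\psi})=i(\theta-\theta')e^{i\psi}dt+e^{-t+i\psi}\bigl(-dt-\tfrac12d[\psi]+i\sigma\,d(Y_\theta-Y_{\theta'})\bigr).
\]
So $(\theta-\theta')\int_s^te^{i\psi}$ equals $O(e^{-s})$ plus a continuous $Q$--martingale whose real and imaginary parts have brackets $O(e^{-2s})$. Apply the exponential martingale inequality.
\end{proof}

\subsection*{Tilting}

For $\bth=(\theta_1,\dots,\theta_k)$, let $\sep(\bth)$ be the least distance between two of the $2k$ numbers $\pm\theta_1,\dots,\pm\theta_k$, and suppose it is positive. We abbreviate $V_j=V_{\theta_j}$, and likewise for other processes. Given $0\le s\le T$, let
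\[
 S_t=\sum_j\bigl(X_j(t)-X_j(s)\bigr),\qquad\mathcal E_t=\exp\bigl(S_t-\tfrac12[S]_t\bigr),\qquad s\le t\le T.
\]
The \emph{tilt at $\bth$ on $[s,T]$} is the probability measure $Q$ with $dQ/d\Pr=\mathcal E_T$. It agrees with $\Pr$ on $\F_s$ and keeps $U$ uniform and independent of $Z$. Conditionally on $\F_t$, it coincides with the tilt on $[t,T]$. By Girsanov's theorem, there is a complex $Q$--Brownian motion $\tilde Z$ such that on $[s,T]$
\begin{equation}\label{eq:girsanov}
 dZ=d\tilde Z+\sum_j\bigl(e^{i\Psi_{\theta_j}}-e^{i\Psi_{-\theta_j}}\bigr)dt .
\end{equation}

Let $\Xi$ be the largest of the suprema in Lemma~\ref{lem:osc}, over distinct $\theta,\theta'\in\{\pm\theta_j\}$, and let $\omega=e^s\sep(\bth)$. Given $\F_s$, the variable $\omega\Xi$ has a Gaussian tail under $Q$. So for fixed $p$, $C_1$ and $c$, in $L^p(Q(\cdot\mid\F_s))$,
\begin{equation}\label{eq:Xi}
 \|\Xi\|_p+\|e^{C_1\Xi}-1\|_p\le C/\omega\qquad\text{whenever }\omega\ge c .
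\end{equation}
Put $\tilde Y_\theta(t)=\re\int_s^te^{-i\Psi_\theta}d\tilde Z$. By \eqref{eq:bracket}, the $2k$ martingales $\tilde Y_{\pm\theta_j}$ have bracket matrix $(t-s)\Id+O(\Xi)$, and $[S]_t=2k(t-s)+O(\Xi)$. Together with \eqref{eq:girsanov}, this gives, for $s\le t\le T$,
\begin{align}
 \prod_j\frac{w_j(t)}{w_j(s)}&=\mathcal E_t\,e^{O(\Xi)},\label{eq:density}\\
 Y_{\pm\theta_j}(t)-Y_{\pm\theta_j}(s)&=\tilde Y_{\pm\theta_j}(t)\pm(t-s)+O(\Xi),\label{eq:Y}\\
 V_j(t)-V_j(s)&=\tilde Y_{-\theta_j}(t)-\tilde Y_{\theta_j}(t)+O(\Xi).\label{eq:V}
\end{align}

\begin{lemma}\label{lem:coupling}
Let $\sep(\bth)\ge\rho$, let $Q$ be the tilt at $\bth$ on $[r,n]$, and condition on $\F_r$. On an extension of the probability space there are $2k$ independent Brownian motions $B_j,B_j'$ on $[r,n]$, started from $V_j(r)$ and $(Y_{\theta_j}+Y_{-\theta_j})(r)$ respectively, such that with $Q$--probability at least $1-e^{-n}$,
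\[
 |V_j-B_j|\le1/n\quad\text{and}\quad|Y_{\theta_j}+Y_{-\theta_j}-B'_j|\le1/n\qquad\text{on $[r,n]$, for all $j$.}
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Y}, \eqref{eq:V} and the tail bound for $\Xi$, it is enough to approximate the vector $\tilde Y=(\tilde Y_{\pm\theta_j})$ within $1/(3n)$ by a standard Brownian motion in $\R^{2k}$. We complete the conditional variance, a device from the martingale central limit theorem (see \cite{Bolthausen}).

Let $\epsilon=n^{-9}$, and stop $\tilde Y$ when the operator norm of $[\tilde Y]_t-(t-r)\Id$ reaches $\epsilon$. Since $\omega\ge e^{(\log n)^2}$, this happens by time $n$ with probability at most $e^{-n^2}$. Cut $[r,n]$ into steps of equal length $\eta\in[n^{-4},2n^{-4}]$. Let $\Delta_l$ and $A_l$ be the increments over step $l$ of the stopped martingale and of its bracket matrix. Then $A_l\le(\eta+2\epsilon)\Id$, and also $A_l\ge(\eta-2\epsilon)\Id$ if no stopping occurs. With new independent standard Gaussian vectors $\gamma_l$, put
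\[
 \Delta_l'=\bigl((\eta+2\epsilon)\Id-A_l\bigr)^{1/2}\gamma_l .
\]
For $v\in\R^{2k}$, the variable $\exp(iv\cdot\Delta_l+\frac12v\cdot A_lv)$ has conditional mean $1$ given everything before step $l$. Integrating first over $\gamma_l$, we see that $\Delta_l+\Delta'_l$ has conditional characteristic function $\exp(-\frac12(\eta+2\epsilon)|v|^2)$. These vectors are thus i.i.d.\ Gaussian. Multiply them by $(1+2\epsilon/\eta)^{-1/2}$ and join their partial sums by independent Brownian bridges. The result is a standard Brownian motion.

When no stopping occurs, its distance from $\tilde Y$ comes from the partial sums of the $\Delta_l'$, from the rescaling, and from the oscillation of either process within a step. Each of these is sub-Gaussian with variance parameter $O(n^{-4})$. A union bound over the steps gives the failure probability $Cn^5e^{-cn^2}$.
\end{proof}

\subsection*{Ballot bounds}

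By reflection, the transition density of $B$ killed at $0$ is
\begin{equation}\label{eq:killed}
 \frac{e^{-(v-v')^2/4T}}{\sqrt{4\pi T}}\bigl(1-e^{-vv'/T}\bigr)\le\frac{vv'}{2\sqrt\pi\,T^{3/2}},\qquad v,v'>0 .
\end{equation}
The ratio of the two sides tends to $1$ when $v,v'=o(\sqrt T)$. In particular, for $h>0$ and $v\in\R$,
\begin{equation}\label{eq:flat}
 \Pr_v\bigl(B\ge-h\text{ on }[0,T],\ B_T\le h\bigr)\le C(v_++h)h^2T^{-3/2}.
\end{equation}

\begin{lemma}\label{lem:ballot}
Let $h,L\ge1$, $T\ge4$ and $v\in\R$. Let $\mathcal B$ be the event that $B_T\le h$ and $B_t\ge-h-f(T-t)$ for all $t\le T$. Let $\tau=\inf\{t\le T:B_t\le1+f(T-t)\}$. Then
\[
 \Pr_v(\mathcal B)\le\frac{Ch^3(v_++R^3)}{T^{3/2}},\qquad
 \Pr_v(\mathcal B,\ \tau\le T-L)\le\frac{Ch^3(v_+L^{-1/5}+R^3)}{T^{3/2}}.
\]
\end{lemma}

\begin{proof}
Let $1\le s\le T/4$. On $\{T-\tau\in[s,2s]\}$ the path is positive until $\tau$, and $B_\tau\le3\sqrt s$. It then hits $0$ within a further time $s$ with conditional probability at least $c$. The hitting time of $0$ has density at most $Cv_+T^{-3/2}$ on $[T/2,T]$, so
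\[
 \Pr_v(T-\tau\in[s,2s])\le Cv_+sT^{-3/2}.
\]
On this event, \eqref{eq:flat} and the Markov property at $\tau$ bound the conditional probability of $\mathcal B$ by $C(h+s^{1/10})^3s^{-3/2}$. The product of the two bounds is at most $Ch^3v_+T^{-3/2}s^{-1/5}$. On $\{T-\tau\ge T/4\}$, the conditional probability of $\mathcal B$ is at most $C(h+R)^3T^{-3/2}$. Summing over $s=2^jL$ proves the second inequality. For the first, take $L=1$ and note that $B\ge-h-1$ throughout on $\mathcal B\cap\{\tau>T-1\}$.
\end{proof}

\subsection*{The derivative martingale}

Fix an admissible interval $I$. For $A\ge1$ let $\tau_\theta=\inf\{t\ge0:V_\theta(t)\le-A\}$, and put
\[
 \Gamma_A=\{\tau_\theta=\infty\ \forall\theta\in I\},\qquad
 J_\theta(t)=1+(V_\theta(t)+A)\one\{\tau_\theta>t\},\qquad\zeta_\theta(t)=J_\theta(t)w_\theta(t).
\]
Note that $J_\theta\ge1$ and that $\zeta_\theta$ increases with $A$.

\begin{lemma}\label{lem:basic}
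The following hold for points of $I$, with constants independent of $A$.
\begin{enumerate}
\item[(a)] $\Pr(\Gamma_A^c)\le Ce^{-A}$, and $\Exp w_\theta(t)\le C$ for $t\ge0$.
\item[(b)] If $k\in\{1,2\}$, $t\ge0$ and $\omega=e^t\sep(\bth)\ge c$, then
\[
 \Exp\Bigl[\prod_j\zeta_j(t+1)\Bigm|\F_t\Bigr]=(1+O(1/\omega))\prod_j\zeta_j(t).
\]
In particular $\Exp\zeta_\theta(t)\le CA$ for integers $t\ge0$.
\item[(c)] For $t\ge1$, \ $\Exp\bigl[(t^{1/10}+|V_\theta(t)|)w_\theta(t);\ |V_\theta(t)|\notin[t^{1/10},t^{3/4}]\bigr]\le Ct^{-1/4}$.
\item[(d)] For $t\ge A^{10}$, \ $\Exp\bigl[\zeta_\theta(t);\ \tau_\theta>t,\ V_\theta(t)\le t^{1/10}\bigr]\le Ct^{-26/25}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $I'$ be an admissible interval with $I$ in its interior. For $\theta\in I'$ put
\[
 \tilde w_\theta(t)=w_\theta(t)\exp\Bigl(e^{-t}\Bigl(C_0+\frac{\sin u_\theta(t)}{2\theta}\Bigr)\Bigr).
\]
We have $du_\theta=2\theta e^tdt+\sigma dX_\theta$ and $d[X_\theta]=2(1-\cos u_\theta)dt$. So for $t\ge0$ the drift of $d\tilde w_\theta/\tilde w_\theta$ is
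\[
 -1+\cos u_\theta+(1-\cos u_\theta)-C_0e^{-t}+O(e^{-t}),
\]
where the last term does not depend on $C_0$. For $C_0$ large, $\tilde w_\theta$ is therefore a positive supermartingale. It is comparable to $w_\theta$, and $\Exp\tilde w_\theta(0)\le C$, which bounds $\Exp w_\theta(t)$. If $V_\theta(t)\le-A$ for some $\theta\in I$, then \eqref{eq:mono} on $[\theta,\theta+ce^{-t}]$ gives $\int_{I'}\tilde w_{\theta'}(t)d\theta'\ge ce^A$. The maximal inequality now bounds $\Pr(\Gamma_A^c)$.

(b) Tilt at $\bth$ on $[t,t+1]$ and condition on $\F_t$. The increments of $J_j$ are those of $V_j$ stopped at $\tau_{\theta_j}$. By \eqref{eq:V}, $J_j(t+1)=J_j(t)+\Delta_j+O(\Xi)$, where $\Delta_j$ is the increment of a $Q$--martingale with bracket at most $4$. Thus $\Exp_Q\Delta_j=0$, and $|\Exp_Q\Delta_1\Delta_2|\le C\Exp_Q\Xi$ if $k=2$. By \eqref{eq:density}, the expectation in (b) equals
\[
 \prod_jw_j(t)\cdot\Exp_Q\Bigl[e^{O(\Xi)}\prod_j\bigl(J_j(t)+\Delta_j+O(\Xi)\bigr)\Bigm|\F_t\Bigr].
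\]
Expand the product, and use \eqref{eq:Xi} and $J_j\ge1$.

(c), (d) Tilt at $\theta$ on $[0,t]$. By \eqref{eq:density} and H\"older's inequality,
\begin{equation}\label{eq:holder}
 \Exp[w_\theta(t)F]\le C\|F\|_{L^{20/19}(Q)}\qquad\text{for $\F_t$--measurable }F\ge0.
\end{equation}
By \eqref{eq:V} and the Dambis--Dubins--Schwarz theorem, $V_\theta(s)=V_\theta(0)+B_{s+O(\Xi)}+O(\Xi)$ for $s\le t$, where $B_0=0$. The variables $V_\theta(0)$ and $\Xi$ have exponential tails. Bounding the oscillation of $B$ on intervals of length $t^{1/10}$, we get $\sup_{[0,t]}|V_\theta-B|\le t^{1/10}$ outside an event of $Q$--probability $Ce^{-ct^{1/10}}$. Hence
\[
 Q(|V_\theta(t)|\le t^{1/10})\le Ct^{-2/5},\qquad Q(|V_\theta(t)|\ge t^{3/4})\le Ce^{-ct^{1/10}}.
\]
By \eqref{eq:flat}, the event in (d) has $Q$--probability at most $Ct^{-6/5}$, and $J_\theta(t)\le3t^{1/10}$ on it. Since $\|V_\theta(t)\|_{L^2(Q)}\le C\sqrt t$, both claims follow from \eqref{eq:holder}.
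\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:D}]
Times are integers in this proof. By Lemma~\ref{lem:basic}(b), the process $\prod_{j<t}(1+Ce^{-j})^{-1}\int_I\zeta_\theta(t)d\theta$ is a nonnegative supermartingale. So $\int_I\zeta_\theta(t)d\theta$ has a finite limit almost surely. On $\Gamma_A$ this integral equals $D_t(I)+(A+1)W_t(I)$. Using both $A$ and $A+1$, and then letting $A\to\infty$, we see that $D_t(I)$ and $W_t(I)$ converge almost surely. On $\Gamma_A$,
\[
 W_t(I)\le t^{-1/10}\bigl(D_t(I)+2AW_t(I)\bigr)+\int_Iw_\theta(t)\one\{|V_\theta(t)|<t^{1/10}\}\,d\theta ,
\]
so $W_t(I)\to0$ by (c). As $\zeta_\theta$ increases with $A$, we conclude that
\begin{equation}\label{eq:trunc}
 0\le\lim_t\int_I\zeta_\theta(t)\,d\theta\le D(I)\quad\text{a.s., with equality on the right on }\Gamma_A .
\end{equation}

Let $\mu_t(A)=\Exp\int_I\zeta_\theta(t)d\theta$. By (b) it has a limit $\mu_\infty(A)=(1+O(e^{-t}))\mu_t(A)$, uniformly in $A$. For fixed $t$, dominated convergence gives $\mu_t(A)/A\to\Exp W_t(I)\in(0,\infty)$ as $A\to\infty$. It follows that $\mu_\infty(A)/A$ tends to some $c_I\in(0,\infty)$. By \eqref{eq:trunc}, Fatou's lemma and (a),
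\[
 1-\Exp e^{-\epsilon D(I)}\le\epsilon\mu_\infty(A)+Ce^{-A}.
\]
The choice $A=\log(1/\epsilon)$ gives the upper bound in \eqref{eq:laplace}.

For the lower bound we use a truncated second moment, as is done for critical chaos (see \cite{Lacoin}). Let
\[
 \tilde\zeta_\theta(t)=\zeta_\theta(t)\one\{\tau_\theta>t,\ V_\theta(j)>j^{1/10}\text{ for all integers }j\in[A^{10},t]\}.
\]
By (a), (b) and (d), $\Exp[\zeta_\theta(t)-\tilde\zeta_\theta(t)]\le\Exp w_\theta(t)+C\sum_jj^{-26/25}\le C$. Given $\theta\neq\theta'$, let $j=\min(t,\lceil\log_+(1/|\theta-\theta'|)\rceil)$. Iterating (b) with $k=2$ from time $j$ gives
\[
 \Exp[\tilde\zeta_\theta(t)\tilde\zeta_{\theta'}(t)]\le C\,\Exp[\zeta_\theta(j)\tilde\zeta_{\theta'}(j)]\le CA\,\|\tilde\zeta_{\theta'}(j)\|_\infty .
\]
We always have $\tilde\zeta_{\theta'}(j)\le e^{j+A}$, and for $j\ge A^{10}$ we have $\tilde\zeta_{\theta'}(j)\le C\exp(j-\frac12j^{1/10})$. The pairs with a given $j$ have measure at most $Ce^{-j}$. So $\int_I\tilde\zeta_\theta(t)d\theta$ has second moment at most $CA^{11}e^A$. Using \eqref{eq:trunc} and $1-e^{-v}\ge v-v^2$, we get
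\[
 1-\Exp e^{-\epsilon D(I)}\ge\epsilon(\mu_\infty(A)-C)-C\epsilon^2A^{11}e^A .
\]
Taking $A=\log(1/\epsilon)-11\log\log(1/\epsilon)$ proves \eqref{eq:laplace}. In particular $\Pr(D(I)>0)>0$.

Finally, by \eqref{eq:shift}, replacing $Z$ by $Z_{1+\cdot}$ turns $D_t(I)$ into $e^2(D_{t+1}(I/e)-2W_{t+1}(I/e))$. It thus turns $D(I)$ into $e^2D(I/e)$, and $D^\pm$ into a variable that is at most $e^2D^\pm$. The event $\{D^\pm>0\}$ therefore contains its preimage under this shift, up to a null set. The shift of Brownian increments is measure preserving and ergodic, so the event has probability $0$ or $1$. We have just seen that the probability is positive.
\end{proof}

\section{Main theorem}\label{sec:main}

\subsection*{The one--point upper bound}

Let $I$ be admissible, $\theta\in I$, $n/2\le t\le n$, $b\in\R$ and $h\ge1$. Then
\begin{multline}\label{eq:onepoint}
 \Pr\bigl(V_\theta(t')\ge b-h-f(t-t')\ \forall t'\in[r,t],\ V_\theta(t)\le b\bigm|\F_r\bigr)\\
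 \le Ch^3n^{-3/2}e^{b-t}\bigl((V_\theta(r)-b)_++R^3\bigr)w_\theta(r).
\end{multline}
Indeed, call the event $E$ and tilt at $\theta$ on $[r,n]$. By \eqref{eq:density} and \eqref{eq:Xi}, the left side is at most $e^{b-t}w_\theta(r)(Q(E\mid\F_r)+Ce^{-r})$. Now apply Lemmas~\ref{lem:coupling} and~\ref{lem:ballot}.

\begin{lemma}\label{lem:barrier}
Let $\Omega_z(I)$ be the event that $V_\theta(t)>a-z-f(n-t)$ for all $\theta\in I$ and $t\in[r,n]$. There are $C$ and $n_0\ge2$ such that $\Pr(\Omega_z(I)^c)\le Cze^{-z}$ for all $z\ge1$ and $n\ge n_0$.
\end{lemma}

\begin{proof}
Take $A=z$ in Lemma~\ref{lem:basic}, and $n$ so large that $R>a$ and $R^3\le r^{1/10}$. By part (a) it suffices to bound $\Pr(\Gamma_z\setminus\Omega_z(I))$. On this event let $t^*$ be the first time at which some point of $I$ violates the barrier. Then $f(n-t^*)<a$, so $t^*\in(n-s-1,n-s]$ for an integer $s\in[0,a^{10}]$.

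For each such $s$ put $t=n-s-1$ and $b_j=a-z-s^{1/10}+2/\sigma+j$. Take a net of $I$ with spacing at most $e^{s-n}$ and at most $Ce^t$ points, containing the right endpoint. By \eqref{eq:mono}, some point $\theta$ of the net satisfies
\[
 \tau_\theta>r,\qquad V_\theta(t')>a-z-f(n-t')\ \ \forall t'\in[r,t],\qquad\min_{[t,t+1]}V_\theta\le b_0 .
\]
Split according to the least integer $j\ge0$ with $V_\theta(t)\le b_j$. Given $\F_t$, the last condition has probability at most $Ce^{-2j}$, since $d[X_\theta]\le4\,dt$. As $f$ is subadditive, the middle condition implies the barrier in \eqref{eq:onepoint} with $b=b_j\ge-z$ and $h=j+1+2/\sigma$. By parts (a)--(c) of Lemma~\ref{lem:basic},
\[
 \Exp\bigl[(|V_\theta(r)|+z+R^3)w_\theta(r);\ \tau_\theta>r\bigr]\le Cz .
\]
Since $e^a=n^{3/2}$, summing over the net, $j$ and $s$ gives
\[
 \Pr(\Gamma_z\setminus\Omega_z(I))\le Cz\sum_{s,j\ge0}(j+1)^3e^{-2j}e^{-z-s^{1/10}+j}\le Cze^{-z}.\qedhere
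\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
On $\Omega_z(I)$ we have $H_n^*(I)\le z+2\pi/\sigma$. By \eqref{eq:shift}, for any interval $I$ and $0\le j\le n-2$,
\begin{equation}\label{eq:scale}
 H_n^*(e^{-j}I)\overset{(d)}{=}H^*_{n-j}(I)-(m_n-m_{n-j}),\qquad m_n-m_{n-j}\ge j .
\end{equation}
So for integers $0\le j\le n-n_0$, the intervals $\pm e^{-j}[1/e,1]$ contribute at most $C(y+j)e^{-y-j}$ to the probability. On the rest of $[-1,1]$, the supremum of $H_n$ is stochastically dominated by $C(1+N(e^{n_0}))$, and \eqref{eq:over} applies.
\end{proof}

\subsection*{The lattice and the good points}

Fix $I_\alpha$ and $y_\alpha$ as in Theorem~\ref{thm:local}, and let $\mathcal I=\bigcup I_\alpha$. Choose disjoint admissible intervals $I_\alpha'$ with $I_\alpha$ in their interiors, and set $y(\theta)=y_\alpha$ on $I'_\alpha$. Define
\[
 \Lambda=\Bigl\{\theta\in\bigcup I_\alpha':2\theta e^n+\sigma(m_n+y(\theta))\in2\pi\Z\Bigr\},\qquad\hV_\theta=V_\theta-a+y(\theta).
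\]
In each $I_\alpha'$ this is a lattice of spacing $\pi e^{-n}$. Call $\theta\in\Lambda$ \emph{high} if $H_n(\theta)\ge m_n+y(\theta)$. Since $N_n$ is nondecreasing and integer valued,
\begin{equation}\label{eq:lattice}
 \text{if $\theta\in I_\alpha$ and $H_n(\theta)\ge m_n+y_\alpha$, then $\min(\Lambda\cap[\theta,\infty))$ is high.}
\end{equation}
Almost surely $N_n$ is continuous at all points of $\Lambda$. On that event, $H_n^*(I_\alpha)\ge y_\alpha$ implies that $H_n(\theta)\ge m_n+y_\alpha$ for some $\theta\in I_\alpha$: if the supremum equals $m_n+y_\alpha$, a maximizing sequence accumulates at a point of $\Lambda$.

For $\theta\in\Lambda$ we have $u_\theta(n)=2\theta e^n+\sigma(m_n+y(\theta))-\sigma\hV_\theta(n)$. Writing $\{\phi\}\in[0,2\pi)$ for $\phi$ modulo $2\pi$, we obtain
\begin{equation}\label{eq:high}
 \theta\text{ is high}\iff\sigma\hV_\theta(n)\le\{\Psi_{-\theta}(n)-U\}.
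\end{equation}
So $\hV_\theta(n)\le0$ is sufficient for this, and $\hV_\theta(n)\le2\pi/\sigma$ is necessary.

Fix $z\ge2$ and an integer $\ell\ge1$, and let $K=\lceil e^\ell\rceil$. Put $g_\theta=u_{\theta+K\pi e^{-n}}-u_\theta\ge0$, and define the $\F_r$--measurable set and weights
\[
 \Lambda_0=\bigl\{\theta\in\Lambda\cap\mathcal I:r^{1/10}\le V_\theta(r)\le r^{3/4},\ g_\theta(r)\le e^{-n/2}\bigr\},\qquad
 p_\theta=e^{-n-y(\theta)}V_\theta(r)w_\theta(r).
\]
For $\theta\in\Lambda\cap\mathcal I$ let
\[
 \A_\theta=\{\theta\text{ is high, and }\hV_\theta(t)\ge-z-f(n-t)\ \forall t\in[r,n]\}.
\]
We say that $\theta\in\Lambda_0$ is
\begin{itemize}
\item \emph{good} if $\A_\theta$ holds and $\hV_\theta(t)\ge f(n-t)$ for all $t\in[r,n-\ell]$;
\item \emph{terminal} if none of the next $K$ points of $\Lambda$ to its right is high;
\item \emph{crowded} if some good $\theta'$ satisfies $K\pi e^{-n}<\theta'-\theta\le\rho$ or $|\theta'+\theta|\le\rho$;
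\item a \emph{leader} if it is good, terminal and not crowded.
\end{itemize}
Any tuple of distinct leaders has separation at least $\rho$.

From now on, constants may also depend on $z$ and the $y_\alpha$. They depend on $\ell$ only when written $C_\ell$ or $c_\ell$. Terms $o(1)$ are deterministic, uniform over the points considered, and vanish as $n\to\infty$ with all other parameters fixed. Terms $o_\Pr(1)$ vanish in probability.

\begin{lemma}\label{lem:weights}
Let $\Sigma=\pi^{-1}\sum_\alpha e^{-y_\alpha}D(I_\alpha)$. Then
\[
 \sum_{\theta\in\Lambda_0}p_\theta=\Sigma+o_\Pr(1),\qquad
 e^{-n}\sum_{\theta\in(\Lambda\cap\mathcal I)\setminus\Lambda_0}(|V_\theta(r)|+R^3)w_\theta(r)=o_\Pr(1).
\]
The sum of $p_\theta$ over the points of $\Lambda_0$ in any interval of length $4\rho$ is $o(1)$.
\end{lemma}

\begin{proof}
We may work on the events $\Gamma_A$ of all the $I_\alpha$, with $A$ fixed. Then no point has $V_\theta(r)\le-r^{1/10}$. In the second sum, the points with $|V_\theta(r)|\notin[r^{1/10},r^{3/4}]$ contribute $o_\Pr(1)$ by Lemma~\ref{lem:basic}(c). Each remaining point contributes at most $Ce^{r-n}$ and has $g_\theta(r)>e^{-n/2}$. As $\Exp g_\theta(r)=2\pi Ke^{r-n}$, the expected number of those points is at most $C_\ell e^{r+n/2}$. This proves the second claim.

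By monotonicity of $u_\theta$, the total variation of $\theta\mapsto V_\theta(r)$ on $I_\alpha$ has mean at most $Ce^r$. The function $ve^{-v}$ is bounded and Lipschitz on $[-A,\infty)$. Since $e^{2r-n}\to0$, the Riemann sum $\pi e^{-n}\sum_{\Lambda\cap I_\alpha}V_\theta(r)w_\theta(r)$ equals $D_r(I_\alpha)+o_\Pr(1)$. The first claim now follows from the second and Proposition~\ref{prop:D}. The sum in the last claim is at most $C\rho\exp(r-\frac12r^{1/10})$.
\end{proof}

\subsection*{Many point bounds}

Condition on $\F_r$, and let $\bth\in\Lambda_0^k$ have $\sep(\bth)\ge\rho$. Let $Q$ be the tilt at $\bth$ on $[r,n]$, and put
\[
 \A=\bigcap_j\A_{\theta_j},\qquad\nu=\Bigl(\prod_j\frac{n^{3/2}}{V_j(r)}\Bigr)\,Q(\,\cdot\mid\F_r).
\]
We write $\nu[F;E]=\int_EF\,d\nu$. The measure $\nu$ has mass at most $n^{3k/2}$, while $\omega\ge e^{(\log n)^2}$. Also $\hV_j(n)\le2\pi/\sigma$ on $\A$. So \eqref{eq:density} and \eqref{eq:Xi} give
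\begin{equation}\label{eq:nu}
 \Pr(E\mid\F_r)=\Bigl(\nu\bigl[e^{\sum_j\hV_j(n)};E\bigr]+o(1)\Bigr)\prod_jp_{\theta_j}\qquad\text{for every event }E\subset\A .
\end{equation}
On $\Lambda_0$ we have $\hV_j(r)=(1+o(1))V_j(r)$ and $R^3=o(1)V_j(r)$. Lemmas~\ref{lem:coupling} and~\ref{lem:ballot} therefore give $\nu(\A)\le C$, whence
\begin{equation}\label{eq:crude}
 \Pr(\A\mid\F_r)\le C\prod_jp_{\theta_j}.
\end{equation}
They also give, for $L\ge1$,
\begin{equation}\label{eq:repulsion}
 \nu\bigl(\A,\ \hV_j(t)<f(n-t)\text{ for some $j$ and some }t\in[r,n-L]\bigr)\le CL^{-1/5}+o(1).
\end{equation}

For $s\ge1$, let $\A^s\supset\A$ be the event that, for all $j$,
\[
 \hV_j(t)\ge-z-f(n-t)\ \ \forall t\in[r,n-s]\qquad\text{and}\qquad\min_{[n-s,n]}\hV_j\le s+2\pi/\sigma .
\]

\begin{lemma}\label{lem:late}
Let $1\le s\le n^{1/10}$. Then $\nu(\A^s,\ \max_j\hV_j(n-s)>2s)\le Ce^{-cs}$. If $E$ is an event with $Q(E\mid\F_{n-s})\le\epsilon$, then $\nu(\A^s\cap E)\le Cs^{3k+1}\sqrt\epsilon$.
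\end{lemma}

\begin{proof}
Split according to the least integer $q\ge1$ with $\max_j\hV_j(n-s)\le q$. Apply Lemma~\ref{lem:coupling}, and Lemma~\ref{lem:ballot} with $h=q+z+s+1$. They show that the barrier on $[r,n-s]$, together with a given value of $q$, has $\nu$--measure at most $C(q+s)^{3k}$. Given $\F_{n-s}$, the condition on the minimum has $Q$--probability at most $C\exp(-c(q-s)_+^2/s)$, by \eqref{eq:V} on $[n-s,n]$. Summing over $q>2s$ proves the first claim. For the second, bound the conditional probability of the intersection by the geometric mean of the two bounds, and sum over all $q$.
\end{proof}

Let $\mathcal O$ be the event that two high points satisfy $|\theta+\theta'|<e^{\ell-n}$. On this event $H_n(\theta)-H_n(-\theta')\ge2m_n-C$. So one of $O(e^n)$ unit intervals contains at least $c_\ell n$ points of the $\Sine$ process $\{e^n\theta:\Psi_\theta(n)\in U+2\pi\Z\}$. By \eqref{eq:over} and translation invariance,
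\begin{equation}\label{eq:O}
 \Pr(\mathcal O)\le C_\ell e^{-c_\ell n^2}.
\end{equation}

\begin{lemma}\label{lem:crowd}
If $\bth\in\Lambda_0^k$ and $\sep(\bth)\ge2\rho$, then
\[
 \Pr(\A,\text{ some $\theta_j$ is crowded}\mid\F_r)\le\bigl(Ce^{-c\ell^{1/10}}+o(1)\bigr)\prod_jp_{\theta_j}+\Pr(\mathcal O\mid\F_r).
\]
\end{lemma}

\begin{proof}
Let $d(\theta')$ be the distance from $\theta'$ to $\{\pm\theta_1,\dots,\pm\theta_k\}$. Let $E_s$ be the event that some good $\theta'$ has $d(\theta')\le\rho$ and $e^{s-n}\le d(\theta')<e^{s+1-n}$. Outside $\mathcal O$, the event in the lemma implies $E_s$ for an integer $s$ with $\ell\le s\le n-r+(\log n)^2$.

Fix such an $s$ and a point $\theta'\in\Lambda_0$ in this range of distances. Let $t=\max(n-s,r)$. The tuple $(\bth,\theta')$ has separation at least $e^{-t}$. Apply \eqref{eq:density} on $[t,n]$ to both $\bth$ and $(\bth,\theta')$, and then \eqref{eq:Xi} to the latter. This gives
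\[
 \Exp_Q\bigl[w_{\theta'}(n)/w_{\theta'}(t)\bigm|\F_t\bigr]\le C .
\]
If $\theta'$ is good, then $\hV_{\theta'}(t)\ge f(n-t)$ and $\hV_{\theta'}(n)\le2\pi/\sigma$, so the ratio is at least $ce^{n-t+f(n-t)}$. There are at most $Ce^s$ choices of $\theta'$. By Markov's inequality,
\[
 Q(E_s\mid\F_t)\le Ce^{s-(n-t)-f(n-t)} .
\]
For $s\le n^{1/10}$ the right side is $Ce^{-s^{1/10}}$. By Lemma~\ref{lem:late}, the sum of $\nu(\A\cap E_s)$ over these $s\ge\ell$ is at most $Ce^{-c\ell^{1/10}}$. For larger $s$ the right side is at most $Ce^{(\log n)^2-R}$, so those $E_s$ have total $\nu$--measure $o(1)$. Now use \eqref{eq:nu}.
\end{proof}

\subsection*{Fine estimate}

\begin{proposition}\label{prop:fine}
There is a number $\kappa_{z,\ell}\in[0,C]$, depending only on $\beta$, $z$ and $\ell$, such that for every $k$ and all $\bth\in\Lambda_0^k$ with $\sep(\bth)\ge\rho$,
\[
 \Pr(\text{all $\theta_j$ are good and terminal}\mid\F_r)=\bigl(\kappa_{z,\ell}^k+o(1)\bigr)\prod_jp_{\theta_j}.
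\]
\end{proposition}

\begin{proof}
Call the event $E$. By \eqref{eq:nu} we must find the limit of $\nu[e^{\sum\hV_j(n)};E]$. Fix $L\ge\ell$ and put $t_0=n-L$.

\medskip\noindent\emph{Step 1: splitting at time $t_0$.}
Let $E_0$ be the event that, for all $j$, $\hV_j\ge0$ on $[r,t_0]$ and $\hV_j(t_0)\le2L$. Let $E_1$ be the event that every $\theta_j$ is high and terminal and that
\[
 \iota_j:=\inf_{0\le s\le L}\bigl(\hV_j(n-s)-b(s)\bigr)\ge0,\qquad\text{where }
 b(s)=\begin{cases}-z-s^{1/10},&s<\ell,\\ s^{1/10},&s\ge\ell.\end{cases}
\]
Both $E$ and $E_0\cap E_1$ are contained in $\A$. By \eqref{eq:repulsion} and the first claim of Lemma~\ref{lem:late},
\begin{equation}\label{eq:step1}
 \nu\bigl(E\,\triangle\,(E_0\cap E_1)\bigr)\le CL^{-1/5}+o(1).
\end{equation}

\medskip\noindent\emph{Step 2: neighboring phases are still close at time $t_0$.}
For $0\le m\le K$ put
\[
 \psi^\pm_{j,m}=\pm\bigl(\Psi_{\pm(\theta_j+m\pi e^{-n})}-\Psi_{\pm\theta_j}\bigr),\qquad
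 dZ_j^+=e^{-i\Psi_{\theta_j}}d\tilde Z,\qquad dZ_j^-=-\overline{e^{-i\Psi_{-\theta_j}}d\tilde Z}.
\]
Each $Z_j^\pm$ is a complex $Q$--Brownian motion, and $0\le\psi_{j,m}^\pm\le g_j=\psi^+_{j,K}+\psi^-_{j,K}$. By \eqref{eq:sde} and \eqref{eq:girsanov}, $\psi=\psi^\pm_{j,m}$ satisfies on $[r,n]$
\begin{equation}\label{eq:rel}
 d\psi=\bigl(m\pi e^{t-n}+\sigma(\cos\psi-1)\bigr)dt+\sigma\re\bigl[(e^{-i\psi}-1)\,dZ_j^\pm\bigr]+d\mathcal R .
\end{equation}
Here $d\mathcal R$ is a sum of at most $4k$ terms $\pm\sigma\cos(\Psi_\theta-\Psi_{\theta'})dt$ with $|\theta-\theta'|\ge\rho/2$. Since $\cos\psi\le1$, Lemma~\ref{lem:osc} yields
\begin{equation}\label{eq:g}
 \Exp_Q[g_j(n-s)\mid\F_t]\le g_j(t)+C_\ell e^{-s}\qquad\text{for }0\le s\le(\log n)^2,\ r\le t\le n-s .
\end{equation}

Call $s$ \emph{bad} if $\max_jg_j(n-s)>e^{-s/2}$, and let $s^*$ be the largest of the numbers $L,2L,4L,\dots$ not exceeding $(\log n)^2$. As $g_j(r)\le e^{-n/2}$, \eqref{eq:g} shows that $s^*$ is bad with probability at most $C_\ell e^{-s^*/2}$ under $Q(\cdot\mid\F_r)$. That event has $\nu$--measure $o(1)$. For $s\le s^*/2$, the event that $s$ is bad and $2s$ is not has $Q$--probability at most $C_\ell e^{-s/2}$ given $\F_{n-2s}$. Moreover $E_0\subset\A^{2s}$ for $s\ge L$. Applying Lemma~\ref{lem:late} and summing over $s=L,2L,\dots,s^*/2$, we get
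\begin{equation}\label{eq:step2}
 \nu(E_0,\ L\text{ is bad})\le C_\ell e^{-cL}+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: the interval $[t_0,n]$.}
Let $\Pi_j$ consist of the path $(V_j(t_0+t)-V_j(t_0))_{0\le t\le L}$, the increment $Y_{-\theta_j}(n)-Y_{-\theta_j}(t_0)$, and the values $\psi^\pm_{j,m}(n)$. We use the uniform distance on these data. By \eqref{eq:Y} and \eqref{eq:V}, the first two components are fixed affine functions of the increments of $(Z_j^+,Z_j^-)$, up to $O(\Xi)$.

Let $\mu$ be the law that $\Pi_j$ would have if the terms $O(\Xi)$ and $\mathcal R$ were absent, all $\psi^\pm_{j,m}(t_0)$ were zero, and $Z_j^+,Z_j^-$ were independent. It depends only on $\beta$, $K$ and $L$. Put $s=L/(2+2\sigma)$ and $\eta=e^{-s/2}$. We claim that, if $L$ is not bad,
\begin{equation}\label{eq:BL}
 d_{\mathrm{BL}}\Bigl(Q\bigl((\Pi_1,\dots,\Pi_k)\in\cdot\bigm|\F_{t_0}\bigr),\ \mu^{\otimes k}\Bigr)\le C_\ell\eta^2+o(1),
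\end{equation}
where $d_{\mathrm{BL}}$ is the bounded Lipschitz distance. We make the three changes in turn, conditionally on $\F_{t_0}$ and with $\Xi$ referring to $[t_0,n]$.

First, $\Xi$ and $\sup_{[t_0,n]}|\mathcal R-\mathcal R(t_0)|$ are $o(1)$ in $L^2$. The coefficients of \eqref{eq:rel} are Lipschitz and $L$ is fixed. By Gronwall's inequality, removing these terms changes $\Pi_j$ by $o(1)$ in $L^2$.

Second, let $\psi$ and $\psi^0$ solve \eqref{eq:rel} without $\mathcal R$, with $\psi(t_0)\in[0,e^{-L/2}]$ and $\psi^0(t_0)=0$. By the comparison theorem, $\psi\ge\psi^0\ge0$. The process $\psi(t)+m\pi(e^{-s}-e^{t-n})$ is a nonnegative supermartingale on $[t_0,n-s]$. So $\psi$ reaches $\pi$ by time $n-s$ with probability at most $C_\ell e^{-s}$. Until it does, $\psi-\psi^0$ is a supermartingale, because the cosine decreases on $[0,\pi]$. On $[n-s,n]$, the conditional mean of $\psi-\psi^0$ grows by a factor of at most $e^{\sigma s}$. Hence
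\[
 \Exp_Q\bigl[\min(1,\psi(n)-\psi^0(n))\bigm|\F_{t_0}\bigr]\le C_\ell e^{-s}+e^{\sigma s-L/2}\le C_\ell\eta^2 .
\]

Third, the cross brackets between different members of $\{Z_j^\pm\}$ are $O(\Xi)$. Take any sequence $n\to\infty$, with any tuples and any values of the phases at $t_0$. By the martingale central limit theorem, the increments of these $2k$ processes on $[t_0,n]$ converge jointly to independent complex Brownian motions. Each $\psi^0(n)$ is a fixed measurable function of the increments of a single $Z_j^\pm$, whose law is Wiener measure for every $n$. This function can be approximated in Wiener measure by continuous ones, so the values $\psi^0(n)$ converge jointly with the $Z_j^\pm$. As the sequence was arbitrary, the convergence is uniform, and \eqref{eq:BL} follows.

\medskip\noindent\emph{Step 4: smoothing $E_1$.}
Under $Q$, the variable $U'=U+\sigma\re(Z_n-Z_r)$ is uniform modulo $2\pi$ and independent of $Z$. We condition on it; this affects neither \eqref{eq:BL} nor Lemma~\ref{lem:coupling}. Put
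\[
 \phi_j=\Psi_{-\theta_j}(r)-\theta_j(e^n-e^r)+\sigma\bigl(Y_{-\theta_j}(t_0)-Y_{-\theta_j}(r)\bigr)-U'\pmod{2\pi}.
\]
For a given $j$, write $\iota=\iota_j$, $v=\hV_j(n)$, $\psi_m^\pm=\psi^\pm_{j,m}(n)$ and
\[
 \phi=\Psi_{-\theta_j}(n)-U=\phi_j+\sigma\bigl(Y_{-\theta_j}(n)-Y_{-\theta_j}(t_0)\bigr)\pmod{2\pi}.
\]
Then $(\iota,v,\phi,\psi)$ is a function of $(\hV_j(t_0),\phi_j,\Pi_j)$ with Lipschitz constant $C$. By \eqref{eq:high}, the point $\theta_j+m\pi e^{-n}$ is high if and only if
\begin{equation}\label{eq:pattern}
 \sigma v-\psi_m^+-\psi_m^-+2\pi m\le\{\phi-\psi_m^-\}.
\end{equation}
Let $\mathcal P$ be the set of $(\iota,v,\phi,\psi)$ for which $\iota\ge0$ and \eqref{eq:pattern} holds for $m=0$ but for no $m\in\{1,\dots,K\}$; here $\psi_0^\pm=0$. Then $E_1$ says that the data of every $j$ lie in $\mathcal P$. Let
\[
 \chi^+=\bigl(1-\eta^{-1}\dist(\cdot,\mathcal P)\bigr)_+,\qquad\chi^-=\min\bigl(1,\eta^{-1}\dist(\cdot,\mathcal P^c)\bigr).
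\]
We have $\chi^-\le\one_{\mathcal P}\le\chi^+$. Since $v\le2\pi/\sigma$ on $\mathcal P$, the functions $e^v\chi^\pm$ are bounded by $C$ and have Lipschitz constant $C/\eta$. Let $F^\pm(v_0,\phi_0)$ be the mean of $e^v\chi^\pm$ when $\hV_j(t_0)=v_0$, $\phi_j=\phi_0$ and $\Pi_j$ has law $\mu$. These functions are bounded and Lipschitz too. If $L$ is not bad, \eqref{eq:BL} gives, up to errors $C_\ell\eta+o(1)$,
\begin{equation}\label{eq:sandwich}
 \prod_jF^-(\hV_j(t_0),\phi_j)\le\Exp_Q\bigl[e^{\sum\hV_j(n)};E_1\bigm|\F_{t_0},U'\bigr]\le\prod_jF^+(\hV_j(t_0),\phi_j).
\end{equation}

Define
\[
 \kappa^\pm(L)=\int_0^{2L}\!\!\int_0^{2\pi}\frac{v_0}{2\sqrt\pi}\,F^\pm(v_0,\phi_0)\,\frac{d\phi_0}{2\pi}\,dv_0\le CL^2 .
\]
These numbers depend only on $\beta,z,\ell$ and $L$. The difference $\chi^+-\chi^-$ vanishes at distance more than $\eta$ from $\partial\mathcal P$. On $\partial\mathcal P$, either $\iota=0$, or $\phi$ is congruent modulo $2\pi$ to one of the numbers $\psi_m^-$, $\sigma v-\psi_m^+$. For fixed $\Pi_j$, the variable $\iota$ is a translate of $v_0$ and $\phi$ is a translate of $\phi_0$. By Fubini's theorem,
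\begin{equation}\label{eq:gap}
 0\le\kappa^+(L)-\kappa^-(L)\le C_\ell L^2\eta .
\end{equation}

\medskip\noindent\emph{Step 5: the interval $[r,t_0]$.}
Apply Lemma~\ref{lem:coupling}. Outside a set of $\nu$--measure $o(1)$, the path $V_j$ is within $1/n$ of $B_j$, and $\phi_j$ is within $C/n$ of $\frac\sigma2(B_j+B_j')(t_0)$ plus a function of $\F_r$ and $U'$. The variables $\frac\sigma2B_j'(t_0)$ are independent of each other and of the $B_j$. Modulo $2\pi$, their densities tend uniformly to $1/(2\pi)$. Now use \eqref{eq:killed}, with the boundaries in $E_0$ moved by $\pm1/n$. Here $T=t_0-r\sim n$, and the starting point is $(1+o(1))V_j(r)=o(\sqrt n)$. We obtain
\begin{equation}\label{eq:step5}
 \nu\Bigl[\prod_jF^\pm(\hV_j(t_0),\phi_j);E_0\Bigr]=\kappa^\pm(L)^k+o(1),\qquad\nu(E_0)\le CL^{2k}+o(1).
\end{equation}

Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:sandwich}--\eqref{eq:step5},
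\[
 \bigl|\nu[e^{\sum\hV_j(n)};E]-\kappa^+(L)^k\bigr|\le CL^{-1/5}+C_\ell L^{2k}e^{-cL}+o(1).
\]
The first term on the left does not depend on $L$ and lies in $[0,C]$. The case $k=1$ is not vacuous: by Lemma~\ref{lem:weights} and $\Pr(\Sigma>0)>0$, the set $\Lambda_0$ is nonempty with positive probability for large $n$. That case shows that $\kappa^+(L)$ is Cauchy as $L\to\infty$, with a limit $\kappa_{z,\ell}\in[0,C]$. Letting $L\to\infty$ for general $k$ finishes the proof.
\end{proof}

\subsection*{The factorial moments}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\mathcal N$ be the number of leaders. Its $k$th factorial moment given $\F_r$ is a sum over tuples $\bth\in\Lambda_0^k$ with $\sep(\bth)\ge\rho$. By Lemma~\ref{lem:weights}, the sum of $\prod_jp_{\theta_j}$ over all tuples with $\sep(\bth)<2\rho$ is $o_\Pr(1)$. By \eqref{eq:crude} we may ignore those tuples. To the others we apply Proposition~\ref{prop:fine} and Lemma~\ref{lem:crowd}. There are $O(e^{kn})$ of them, so the terms $\Pr(\mathcal O\mid\F_r)$ add up to $o_\Pr(1)$ by \eqref{eq:O}. Thus, for each $k$,
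\[
 \bigl|\Exp[\mathcal N(\mathcal N-1)\cdots(\mathcal N-k+1)\mid\F_r]-(\kappa_{z,\ell}\Sigma)^k\bigr|\le Ce^{-c\ell^{1/10}}\Sigma^k+o_\Pr(1).
\]
The numbers $\kappa_{z,\ell}$ are bounded in $\ell$. Let $\ell\to\infty$ along a sequence, chosen in terms of $\beta$ and $z$ only, on which they converge to some $\kappa_z$. Apply the Bonferroni inequalities conditionally on $\F_r$, first with finitely many terms and on the event that $\Sigma$ is below a constant. This gives
\begin{equation}\label{eq:void}
 \lim_\ell\limsup_{n\to\infty}\bigl|\Pr(\mathcal N=0)-\Exp e^{-\kappa_z\Sigma}\bigr|=0 .
\end{equation}

Let $\mathcal H=\{H_n^*(I_\alpha)<y_\alpha\text{ for all }\alpha\}$, so that $\mathcal H\subset\{\mathcal N=0\}$. Take $z\ge1-\min_\alpha y_\alpha$ and consider the following four events.
\begin{enumerate}
\item One of the first $K$ points of $\Lambda$ to the right of some $I_\alpha$ is high. A high point has $w_\theta(n)\ge ce^{n-a}$, so this has probability $o(1)$ by Lemma~\ref{lem:basic}(a).
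\item Some $\Omega_{z+y_\alpha}(I_\alpha)$ fails. By Lemma~\ref{lem:barrier} this has probability at most $C'ze^{-z}$, with $C'$ independent of $z$.
\item $\A_\theta$ holds for some $\theta\in(\Lambda\cap\mathcal I)\setminus\Lambda_0$. This has probability $o(1)$, by Lemma~\ref{lem:weights} and \eqref{eq:onepoint} with $t=n$, $b=a-y(\theta)+2\pi/\sigma$ and $h=z+2\pi/\sigma$.
\item $\A_\theta$ holds for some $\theta\in\Lambda_0$ that is crowded or is not good. By \eqref{eq:nu}, \eqref{eq:repulsion} and Lemma~\ref{lem:crowd}, all with $k=1$, this has probability at most $C\ell^{-1/5}\Sigma+o_\Pr(1)$ given $\F_r$.
\end{enumerate}
Suppose that $\mathcal H$ fails and none of these events occurs. By \eqref{eq:lattice} and the observation after it, some $I_\alpha$ contains a high point. The rightmost high point of $I_\alpha$ is then a leader. With \eqref{eq:void}, this shows that
\[
 \limsup_{n\to\infty}\bigl|\Pr(\mathcal H)-\Exp e^{-\kappa_z\Sigma}\bigr|\le C'ze^{-z}.
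\]
Let $\kappa\in[0,\infty]$ be a limit point of $\kappa_z$ as $z\to\infty$. It does not depend on the intervals or the levels. With the convention $\infty\cdot0=0$, we have shown that $\Pr(\mathcal H)\to\Exp e^{-\kappa\Sigma}$. It remains to prove that $0<\kappa<\infty$, for then we may take $C_\beta=\kappa/\pi$.

If $\kappa=\infty$, then for $I=[1/e,1]$ and every $y$ we would have $\Pr(H_n^*(I)<y)\to\Pr(D(I)=0)<1$. This contradicts Proposition~\ref{prop:tail}.

To see that $\kappa>0$, take $z=2$ and let $\mathcal N'$ count the good points that are not crowded. For $k=1$, Lemma~\ref{lem:coupling} and \eqref{eq:killed} give
\[
 \nu\bigl(\hV_\theta\ge-2\text{ on }[r,n],\ \hV_\theta(n)\in[-1,0]\bigr)\ge c .
\]
This event is contained in $\A_\theta$. By \eqref{eq:nu}, \eqref{eq:repulsion} and Lemma~\ref{lem:crowd}, we can fix $\ell$ so large that $\Exp[\mathcal N'\mid\F_r]\ge c\Sigma-o_\Pr(1)$. Two points counted by $\mathcal N'$ are either at most $K$ lattice steps apart or have separation at least $\rho$. So \eqref{eq:crude} gives $\Exp[(\mathcal N')^2\mid\F_r]\le C_\ell(\Sigma+\Sigma^2)+o_\Pr(1)$. Since $\Pr(\Sigma>0)>0$, the conditional Cauchy--Schwarz inequality yields $\liminf_n\Pr(\mathcal N'>0)>0$. Hence $\lim_n\Pr(\mathcal H)<1$, and $\kappa>0$.
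\end{proof}

\subsection*{Proof of main theorem}

By Proposition~\ref{prop:tail} and \eqref{eq:scale}, for $j\ge0$, $y+j\ge1$ and $n\ge j+2$,
\begin{equation}\label{eq:origin}
 \Pr\bigl(H_n^*([-e^{-j},e^{-j}])\ge y\bigr)\le C(y+j)e^{-y-j},
\end{equation}
where $C$ depends only on $\beta$. Let $I^{(j)}=[e^{-j},1]$. Apply Theorem~\ref{thm:local} to $I^{(j)}$ and $-I^{(j)}$, and let $j\to\infty$. For all $y_+,y_-\in\R$ we get
\[
 \lim_{n\to\infty}\Pr\bigl(H_n^*([0,1])<y_+,\ H_n^*([-1,0])<y_-\bigr)=\Exp\exp\bigl(-C_\beta(e^{-y_+}D^++e^{-y_-}D^-)\bigr).
\]
By Proposition~\ref{prop:tail}, this tends to $1$ as $y_\pm\to\infty$, so $D^\pm<\infty$ almost surely. By Proposition~\ref{prop:D}, $D^\pm>0$ almost surely. The right side is therefore the joint distribution function of $G^\pm+\log(C_\beta D^\pm)$. Multiplying by $\sigma=2/\sqrt\beta$ gives the convergence in Theorem~\ref{thm:main}.

For the tails, \eqref{eq:origin} gives, for $y\ge1$ and $j\ge1$,
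\[
 0\le\Pr(\xi^\pm>\sigma y)-\bigl(1-\Exp e^{-C_\beta e^{-y}D(\pm I^{(j)})}\bigr)\le C(y+j)e^{-y-j}.
\]
By \eqref{eq:laplace}, all limit points of $\Pr(\xi^\pm>\sigma y)/(ye^{-y})$ as $y\to\infty$ lie between $C_\beta c_{\pm I^{(j)}}$ and $C_\beta c_{\pm I^{(j)}}+Ce^{-j}$. Since $j$ is arbitrary, the ratio converges, and its limit is positive and finite. \qed

\end{document}
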